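\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gt}{\widetilde{G}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bpsi}{\boldsymbol{\psi}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
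\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title[Chevalley periods and the Shimura correspondence]{Automorphic representations distinguished by a Chevalley involution and the Shimura correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split simply connected group of type $A$, $D$, $E$ or $G_2$, let $X$ be its symmetric space for a Chevalley involution, and let $\Gt$ be its metaplectic double cover. We extend Jacquet's conjecture on orthogonal periods to this setting and prove it for the generic discrete spectrum over every number field. As a corollary, every generic genuine cuspidal representation of $\Gt$ with non-degenerate Satake parameters has a weak Shimura lift. The main step is a fundamental lemma, for the whole spherical Hecke algebra, between Kloosterman integrals on $X$ and on $\Gt$.
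\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Jacquet \cite{Jac91} conjectured that the cusp forms on $\mathrm{GL}_n$ with a non-zero period over an orthogonal group are those which come from the metaplectic double cover. For $n=2$ this is a form of Waldspurger's theorem, which Jacquet \cite{Jac87} had reproved by comparing two relative trace formulae. All spherical roots of the space of symmetric matrices are of type $N$. The conjectures of Sakellaridis and Venkatesh \cite{SV} leave such roots aside, and Jacquet's prediction is the main indication of what should happen in their presence.

There is precise local evidence. For odd residue characteristic, Zou \cite{Zou} showed that a supercuspidal representation of $\mathrm{GL}_n$ with even central character occurs with multiplicity four in the functions on symmetric matrices. Wang and Zou \cite{WZ} treated the Steinberg representation and interpreted these multiplicities through Whittaker models on the double cover. The introduction of \cite{Zou} describes what the global comparison requires: a fundamental lemma for all Hecke functions, a matching of test functions at the remaining places, and control of the two spectral sides. For the unit function the fundamental lemma is due to Mao \cite{Mao} when $n=3$ and to Do \cite{Do1,Do2} for all $n$. See \cite{Off,CO} for work on the other two points, and \cite{MaoWan} for a recent treatment of Hecke functions in the Hermitian analogue.

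Symmetric matrices belong to a family. Every split group has a Chevalley involution, and the roots of the associated symmetric space are all of type $N$. One may therefore ask whether a double cover governs the spectrum of this space in general. The question includes the existence of the Shimura correspondence, which is part of the Langlands program for covering groups \cite{GG}. The correspondence has been constructed locally for Iwahori-spherical representations \cite{Sav} and for real groups \cite{AH}, and has been studied globally for $\mathrm{GL}_n$ \cite{FK} and for symplectic groups. We know of no earlier general construction of the global lift for the double covers of $\mathrm{Spin}_{2n}$, $E_6$, $E_7$, $E_8$ or $G_2$. This article answers the question for the generic spectrum of all these groups.

\subsection{Statement of the main theorems}

Let $G$ be a pinned, split, simply connected group of type $A$, $D$, $E$ or $G_2$, with centre $Z$, Borel subgroup $B=TN$ and simple root subgroups $x_i,y_i$. Let $g\mapsto g^*$ be the anti-involution which is the identity on $T$ and satisfies $x_i(a)^*=y_i(-a)$. Let $X$ be the connected component of $1$ in $\{g:g^*=g\}$, with the action $x\cdot g=g^*xg$. This action factors through
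\[G'=G/Z[2],\]
where $Z[2]$ is the $2$-torsion of $Z$. The Lie algebra $\mathfrak h$ of a stabilizer has the following type.
\[
\begin{array}{c|cccccc}
G&\mathrm{SL}_n&\mathrm{Spin}_{2n}&E_6&E_7&E_8&G_2\\ \hline
\mathfrak h&\mathfrak{so}_n&\mathfrak{so}_n\times\mathfrak{so}_n&\mathfrak{sp}_8&\mathfrak{sl}_8&\mathfrak{so}_{16}&\mathfrak{so}_4
\end{array}
\]

Let $k$ be a number field with ad\`eles $\A$, let $\psi$ be a non-trivial character of $k\backslash\A$, and let $\psi_N$ be the character of $N(\A)$ with $\psi_N(x_i(a))=\psi(a)$. Let $\Gt(\A)$ be the metaplectic double cover. At almost every place, $\psi$ determines an isomorphism $h\mapsto\tilde h$ from the spherical Hecke algebra of $G'$ to the genuine spherical Hecke algebra of $\Gt$ (\S\ref{cover}). So automorphic representations of both groups have Satake parameters $c=(c_v)$ in the dual group of $G'$. We identify two families that agree almost everywhere. We call $c$ \emph{non-degenerate} if, for infinitely many $v$, the residue cardinality $q_v$ is not an eigenvalue of $\Ad(c_v)$. This holds, for instance, if infinitely many $c_v$ are tempered.

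A \emph{discrete} representation is an irreducible closed subspace of $L^2(G'(k)\backslash G'(\A))$, or of the genuine part of $L^2(G(k)\backslash\Gt(\A))$. We call it \emph{$\psi$-generic} if it is orthogonal to all functions whose $\psi_N$-Fourier coefficient vanishes identically. By orthogonal projection, any discrete representation with a non-zero $\psi_N$-coefficient is isomorphic to a $\psi$-generic one. For $\Phi\in C_c^\infty(X(\A))$ put
\[\Theta_\Phi(g)=\sum_{x\in X(k)}\Phi(x\cdot g),\qquad g\in G'(\A).\]
A discrete representation $\pi$ of $G'(\A)$ is \emph{distinguished} if $\int\Theta_\Phi\,\phi\neq0$ for some $\phi\in\pi$ and some square-integrable $\Theta_\Phi$. For cuspidal $\pi$ this integral unfolds to periods over the stabilizers of rational points of $X$. For generic cuspidal $\pi$ the condition of square-integrability can be dropped, as we show in \S\ref{global}.

\begin{theorem}\label{main}
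For a family $c$ of Satake parameters the following are equivalent.
\begin{enumerate}
\item There is a distinguished $\psi^2$-generic discrete representation of $G'(\A)$ with parameters $c$.
\item The family $c$ is non-degenerate, and there is a $\psi$-generic discrete representation of $\Gt(\A)$ with parameters $c$.
\end{enumerate}
\end{theorem}

Every non-degenerate character of $N(k)\backslash N(\A)$ equals $\psi_N$ for some pinning. We therefore obtain a Shimura lift for all generic characters.

\begin{corollary}
Every globally generic genuine cuspidal representation of $\Gt(\A)$ with non-degenerate Satake parameters has a weak lift to the generic discrete spectrum of $G'(\A)$.
\end{corollary}

Non-degeneracy cannot be omitted: the elementary theta series on $\widetilde{\mathrm{SL}}_2$ have no generic discrete lift. The lift is weak, that is, we assert nothing about its components at the remaining finite set of places.

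The main local result is the following identity. Here $\Delta$ is the product of the fundamental weights, $s$ is an explicit section of the cover over $T$, and $\Gamma$ is a product of Weil indices, all defined in Section 2. We write $\Phi_0$ for the characteristic function of $X(\fo)$.

\begin{theorem}\label{FL}
Let $F$ be a non-archimedean local field with ring of integers $\fo$ and residue characteristic $p\nmid 2|Z|$. If $F$ has characteristic zero, assume that $p$ exceeds a constant depending only on the root system. Let $\psi$ have conductor $\fo$. Then for every spherical Hecke function $h$ on $G'(F)$ and every $t\in T(F)$,
\begin{multline*}
\int_{N(F)^2}\tilde h(n_1^*s(t)n_2)\,\psi_N(n_1n_2)\,dn_1dn_2\\
=|\Delta(t)|^{-1/2}\,\Gamma(t)\int_{N(F)}(\Phi_0*h)(n^*tn)\,\psi_N(n)^2\,dn .
\end{multline*}
\end{theorem}

The restriction on the type of $G$ ensures that the double cover is non-trivial on the $\mathrm{SL}_2$ of every simple root. Our rank one computation needs this property.

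\subsection{Sketch of the proof and the structure of the article}

Section 2 fixes notation. In Section 3 we work over $\mathbb F_q((z))$. We check Theorem \ref{FL} in two elementary situations, one of which is Sali\'e's identity. We then show that in all other situations both sides are small in mean square as $q\to\infty$. A weak bound suffices, and it follows from the action of the root subgroups $\mathrm{SL}_2(\fo)$ on arcs.

In Section 4 we let the zeros of $\Delta(t)$ move along a line, as in the work of Ng\^o \cite{Ngo} and Do \cite{Do1}. The resulting spaces are variants of Zastava spaces; compare \cite{SW}. We prove that both families of integrals are Verdier self-dual, by adapting the cleanness of Whittaker sheaves \cite{FGV}. Their difference is thus self-dual and small in mean square, which forces it to vanish. We never have to construct an isomorphism of sheaves. The interplay of duality and size bounds resembles the characterization of multiple Dirichlet series in \cite{Saw}.

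Section 5 replaces smooth transfer. It shows that an equivariant distribution coming from the discrete spectrum is determined by its restriction to the open Borel orbit, where matching is trivial. Related results for a single representation are in \cite{Sha,AG,AGK}. We must allow infinite sums, since near equivalence classes are not known to be finite for our groups.

Section 6 proves the main theorems. To control the spectral side for $X$, we show that one explicit Hecke operator makes all theta series rapidly decreasing. Regularization by a Hecke operator is an idea familiar from the Siegel--Weil formula \cite{Ich}.

\section{Notation}

\subsection{General notation}

Let $\alpha_i,\alpha_i^\vee,\omega_i$ ($i\in I$) be the simple roots, simple coroots and fundamental weights. Put $r=|I|$ and $\rho=\sum\omega_i$, and write $i\sim j$ for adjacent vertices. The pinning gives homomorphisms $\phi_i:\mathrm{SL}_2\to G$ and $a_i:N\to\mathbb G_a$, and $\psi_N=\psi\circ\sum a_i$. Let $\Lambda$ be the coroot lattice. The cocharacter lattice $\Lambda'$ of $G'$ consists of the elements of $\frac12\Lambda$ that pair integrally with the roots. For $\lambda=\sum\lambda_i\alpha_i^\vee$ put $|\lambda|=\sum\lambda_i$, and write $\lambda\ge0$ if all $\lambda_i\geq0$. The antidominant conjugate of $\mu$ is $\mu^-$.

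Let $V_i$ be the Weyl module of highest weight $\omega_i$, with highest weight vector $\bv_i$. It carries a symmetric bilinear form for which $*$ is the adjoint and $\langle\bv_i,\bv_i\rangle=1$. The matrix coefficients $\langle\cdot,g\,\cdot\rangle$ on the standard basis of the $\phi_i(\mathrm{SL}_2)$-module generated by $\bv_i$ form a matrix
\[\bm_i(g)=\begin{pmatrix}\Delta_i(g)&R_i(g)\\L_i(g)&\Delta_i'(g)\end{pmatrix}.\]
At $g=n_1^*tn_2$ we have $\Delta_i=\omega_i(t)$, $L_i=a_i(n_1)\Delta_i$ and $R_i=a_i(n_2)\Delta_i$. Moreover (see \cite{FZ} for the determinant)
\begin{equation}\label{minors}
\begin{gathered}
\bm_i(\phi_i(A)^*g\phi_i(A'))={}^tA\,\bm_i(g)A',\qquad \bm_i(g^*)={}^t\bm_i(g),\\
\det\bm_i=-P_i,\qquad P_i=\prod_{j\sim i}\Delta_j^{-\langle\alpha_i,\alpha_j^\vee\rangle}.
\end{gathered}
\end{equation}
All exponents in $P_i$ are odd. For $j\ne i$, the function $\Delta_j$ is bi-invariant and $R_j$ is left invariant under $\phi_i(\mathrm{SL}_2)$. Put $\Delta=\prod\Delta_i$.

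We treat the two sides together by means of an index $d\in\{1,2\}$. Put $\bG=G^d$, and use boldface in the same way for subgroups.
\begin{itemize}
\item For $d=1$, let $\bX=X$ and $\bpsi=\psi_N^2$.
\item For $d=2$, let $\bX=G$ with $x\cdot(g_1,g_2)=g_1^*xg_2$, and let $\bpsi=\psi_N\otimes\psi_N$. In this case functions, distributions and representations are understood to be genuine ones on the covers.
\end{itemize}
The map $(t,n)\mapsto t\cdot n$ identifies $T\times\bN$ with the open $\bB$-orbit $\bX^\circ=\{\Delta\neq0\}$. In these coordinates the invariant volume form is $\Delta(t)^d\,dt\,dn$. More generally, let $P=MU$ be a standard parabolic subgroup. The open $P^d$-orbit $\bX_P^\circ$ is defined by $\Delta_i\ne0$ for the simple roots $\alpha_i$ outside $M$, and it is isomorphic to $(\bX\cap M)\times\bU$.

\subsection{A brief recall of the double cover}\label{cover}

Over a local field $F$, the group $\Gt(F)$ is the extension of $G(F)$ by $\{\pm1\}$ attached to the quadratic Hilbert symbol \cite{Ste,BD}. Unipotent subgroups lift canonically. Put $w_i(a)=x_i(a)y_i(-a^{-1})x_i(a)$ and $s_i(a)=w_i(a)w_i(-1)$. Then $s_i(a)s_i(b)=(a,b)s_i(ab)$. The commutator of $s_i(a)$ and $s_j(b)$ is $(a,b)$ if $i\sim j$, and $1$ otherwise.

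Fix a partition $I=I_0\sqcup I_1$ such that no edge lies inside a part. Let $\gamma(a)$ be the Weil index of $y\mapsto\psi(ay^2)$. Define
\[s(t)=\prod_{i\in I_0}s_i(\Delta_i(t))\prod_{i\in I_1}s_i(\Delta_i(t)),\qquad \Gamma(t)=\prod_{i\in I}\gamma(-\Delta_i(t)).\]
Over a number field, $s$ agrees on $T(k)$ with the splitting of $G(k)$, and $\prod_v\Gamma_v=1$ on $T(k)$. The normalized Kloosterman integrals are
\begin{align*}
\Omega(t,\Phi)&=|\Delta(t)|^{1/2}\int_{N(F)}\Phi(t\cdot n)\,\bpsi(n)\,dn&&(d=1),\\
\Omega(t,\Phi)&=|\Delta(t)|\,\Gamma(t)^{-1}\int_{\bN(F)}\Phi(s(t)\cdot n)\,\bpsi(n)\,dn&&(d=2).
\end{align*}
Root subgroups carry the measures that are self-dual for $\psi$.

Now let $F$ be non-archimedean, with uniformizer $\varpi$ and residue field $\kappa$ of odd cardinality $q$, and let $\psi$ have conductor $\fo$. The cover splits over $K=G(\fo)$, compatibly with the root subgroups. Let $\val:T(F)\to\Lambda$ be the valuation. Extend $\Gamma$ to a genuine function by $\Gamma(\pm s(t))=\pm\Gamma(t)$. From $\gamma(a)\gamma(b)=(a,b)\gamma(ab)$ we get
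\[\Gamma(s(t)s(t'))=\Gamma(t)\Gamma(t')\prod_{j\in I_0}(\alpha_j(t),\Delta_j(t')).\]
Hence $\Gamma$ is a genuine character of the maximal abelian subgroup of $\widetilde T$ lying over $\val^{-1}(2\Lambda')$. It is trivial on $T(\fo)$ and on the elements $s_i(a^2)$, so it is a distinguished character in the sense of \cite{Sav,GG}. The metaplectic Satake isomorphism \cite{McN} is
\[f\longmapsto\sum_{\mu\in\Lambda'}\Gamma(\varpi^{2\mu})^{-1}|\Delta(\varpi^{2\mu})|\Big(\int_{N(F)}f(s(\varpi^{2\mu})n)\,dn\Big)e^\mu .\]
It maps the genuine spherical Hecke algebra onto $\C[\Lambda']^W$. For $h$ in the spherical Hecke algebra $\cH$ of $G'(F)$, we let $\tilde h$ be the genuine function with the same Satake transform $\hat h$. Maximal compact subgroups have volume $1$. We put $(\Phi*h)(x)=\int\Phi(x\cdot g^{-1})h(g)\,dg$. Theorem \ref{FL} says that $\Omega(t,\tilde h)=\Omega(t,\Phi_0*h)$.

The groups $\Gt$ and $G'$ have the same Gindikin--Karpelevich factors \cite{McN}, hence the same spherical Plancherel measure \cite{LiW}; see also \cite{Sav}. Thus $h\mapsto\tilde h$ preserves $L^2$-norms. For dominant $\mu\in\Lambda'$, let $f_\mu$ be $q^{-\langle\rho,\mu\rangle}$ times the characteristic function of the double coset of $\varpi^\mu$. By orthogonality and triangularity, $\tilde f_\mu$ is supported over $K\varpi^{2\mu}K$, and
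\begin{equation}\label{basis}
\tilde f_\mu(s(t))=q^{-\langle\rho,2\mu\rangle}\Gamma(t)\qquad\text{if }\val t=2\mu^-.
\end{equation}
Let $h_\mu\in\cH$ be the function whose Satake transform is the irreducible character of highest weight $\mu$. By Macdonald's formula,
\begin{equation}\label{triang}
h_\mu=f_\mu+\sum_{\mu'<\mu}O(q^{-1})f_{\mu'}.
\end{equation}
We write $\Phi_\mu$ for $\Phi_0*h_\mu$ if $d=1$, and for $\tilde h_\mu$ if $d=2$.

Suppose that $F=\kappa((z))$. Then $\Gt(F)$ is obtained from the basic central extension of the loop group by $\mathbb G_m$, by pushing out along the quadratic character $\eta$ of $\kappa^\times$. This extension exists for families of divisors on a curve. It is factorizable, and it splits compatibly over the arc group and over the loop groups of $N$ and $N^*$ \cite{BD,Zhu}. The $\mathbb G_m$-torsor over the Schubert variety $\overline{\mathrm{Gr}}{}^{2\mu}$ carries a self-dual $\eta$-monodromic intersection complex \cite{FL}.

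\begin{lemma}\label{IC}
Normalize the trace function of this complex so that it agrees with $\tilde f_\mu$ on the open orbit. Then it equals $\tilde h_\mu$.
\end{lemma}

\begin{proof}
By the bounds on degrees and weights of stalks, the trace function is $\tilde f_\mu+\sum_{\mu'<\mu}O(q^{-1/2})\tilde f_{\mu'}$. Take its difference with $\tilde h_\mu$ over $\mathbb F_{q^n}$. By \eqref{triang}, each Satake coefficient of the difference tends to $0$ as $n\to\infty$. The weight functors are concentrated in the top degree \cite{FL}, so each such coefficient has the form $\sum_j\pm\zeta_j^n$ with $|\zeta_j|=1$. It therefore vanishes for all $n$.
\end{proof}

\section{Kloosterman integrals for large residue fields}

In this section $F=\kappa((z))$ and $p\nmid2|Z|$. Implied constants depend on $p$ and on the coweights involved, but not on $q$ or $\psi$.

\subsection{Calculation in certain cases}

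For $t\in T(F)$ put
\[\cY_t=\{n\in\bN(F)/\bN(\fo):t\cdot n\in\bX(\fo)\}.\]
This is the set of $\kappa$-points of a variety. It is empty unless $\val t\geq0$, and it is a point if $\val t=0$.

By the Casselman--Shalika formula \cite{CS,FGV}, the function $g\mapsto\int h_\mu(gn)\psi_N^2(n)\,dn$ is supported on $G'(\fo)\varpi^{\mu^-}N(F)$, with value $q^{-\langle\rho,\mu\rangle}$ at $\varpi^{\mu^-}$. Writing $t_\nu=t\varpi^{-\nu}$, we deduce
\begin{equation}\label{expX}
\Omega(t,\Phi_0*h_\mu)=|\Delta(t_{2\mu^-})|^{1/2}\sum_{n\in\cY_{t_{2\mu^-}}}\psi_N^2(\varpi^{-\mu^-}n\varpi^{\mu^-}).
\end{equation}
On the cover put $c_\nu(f)=|\Delta(\varpi^\nu)|\int f(s(\varpi^\nu)n)\psi_N(n)\,dn$ for $\nu\in\Lambda$. The number $c_\nu(\tilde h_\mu)$ vanishes unless $\nu$ is antidominant and $\nu\geq2\mu^-$. By \eqref{basis}, $c_{2\mu^-}(\tilde h_\mu)=\Gamma(\varpi^{2\mu^-})$. The Iwasawa decomposition gives
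\begin{multline}\label{expG}
\Omega(t,\tilde h_\mu)=\Gamma(t)^{-1}\sum_\nu c_\nu(\tilde h_\mu)\,|\Delta(t_\nu)|\\
\times\sum_{(n_1,n_2)\in\cY_{t_\nu}}\tilde h_0\big(n_1^*s(t)s(\varpi^\nu)^{-1}n_2\big)\,\psi_N(n_1)\,\psi_N(\varpi^{-\nu}n_2\varpi^\nu).
\end{multline}

\begin{lemma}\label{exact}
The following hold for both $d=1$ and $d=2$.
\begin{enumerate}
\item $\Omega(t,\Phi_\mu)=0$ unless $\val t\geq2\mu^-$, and $\Omega(t,\Phi_\mu)=1$ if $\val t=2\mu^-$.
\item If $\val t=\alpha_i^\vee$, then $\Omega(t,\Phi_0)=q^{-1/2}\sum_y\psi(2y/\Delta_i(t))$, where $y\in\kappa$ runs over the square roots of the reduction of $P_i(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{expX} and \eqref{expG}, since $\Gamma$ is a character over $\val^{-1}(2\Lambda')$.

For (2) take $\varpi=\Delta_i(t)$. The other $\Delta_j(t)$ are units, so only the root subgroup $x_i$ contributes. For $d=1$ the formula follows from \eqref{minors}. For $d=2$ the points of $\cY_t$ are the pairs $(x_i(b'/\varpi),x_i(b/\varpi))$ with $bb'\equiv P_i(t)$. For a unit $b$, the Steinberg relations give
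\begin{align*}
x_i(-\varpi b)w_i(b)&=y_i(-1/\varpi b)\,w_i(-\varpi b)w_i(b)\,x_i(b/\varpi)\\
&=(\varpi,-b)\,y_i(-1/\varpi b)\,s_i(\varpi)\,x_i(b/\varpi),
\end{align*}
and the left side lies in $K$. Moreover $s(t)=t's_i(\varpi)$ with $t'\in T(\fo)$, up to the factor $\eta(P_i(t))$ if $i\in I_0$. Up to the same factor, the unnormalized integral is therefore
\[\sum_{b\in\kappa^\times}\eta(-b)\,\psi\big((b+P_i(t)/b)/\varpi\big)=q^{1/2}\gamma(-\varpi)\sum_{y^2\equiv P_i(t)}\psi(2y/\varpi).\]
This is Sali\'e's identity. The right side vanishes unless $\eta(P_i(t))=1$, and $\Gamma(t)=\gamma(-\varpi)$.
\end{proof}

\subsection{Dimension estimates}

Let $\ba:\cY_t\to(F/\fo)^{dr}$ record the simple root coordinates.

\begin{proposition}\label{dim}
Let $\lambda=\val t\geq0$ be non-zero, and let $\cY$ be an irreducible component of $\cY_t$ over $\bar\kappa$.
\begin{enumerate}
\item If $d=1$, then $\dim\cY\le(|\lambda|-1)/2$. If equality holds and $|\lambda|>1$, then $\ba$ is not constant on $\cY$.
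\item If $d=2$, then $\dim\cY\le|\lambda|$, and $(a_i(n_1))_{i\in I}$ is not constant on $\cY$. If $\dim\cY=|\lambda|>1$, then $\dim\ba(\cY)\geq2$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work over $\bar\kappa$. Let $C_\lambda$ be the set of $x\in\bX(\fo)$ with $\val\Delta_i(x)=\lambda_i$ for all $i$. It is pulled back from a jet scheme, so it has components and codimensions. The set $C=t\cdot\cY\,\bB(\fo)$ is a component of $C_\lambda$. The formula for the volume form gives
\[\codim C=d|\lambda|-\dim\cY.\]

Let $K_i=\phi_i(\mathrm{SL}_2(\fo))$ act on $\bX(\fo)$, by right multiplication if $d=2$. Among the $\Delta_j$ it changes only $\Delta_i$. So the generic point of $CK_i$ lies in $C_{\lambda-\varepsilon_i\alpha_i^\vee}$ for some $\varepsilon_i\geq0$. If $\varepsilon_i=0$, then $\overline C$ is stable under $K_i$, because $C$ is a component. The $K_i$ generate $G(\fo)$, which acts transitively on $\bX(\fo)$. Hence
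\begin{equation}\label{top}
\text{some }\varepsilon_i\text{ is positive whenever }\lambda\neq0.
\end{equation}
For such an $i$ we have $\codim C\geq\codim CK_i+\delta$. Here $\delta$ is the codimension, among primitive vectors of $\fo^2$, of the zeros modulo $z^{\varepsilon_i}$ of a primitive form. By \eqref{minors}, this form is a multiple of the quadratic form $\bm_i(x)$ if $d=1$, and of the linear form $(\Delta_i(x),R_i(x))$ if $d=2$, for generic $x\in C$.

\emph{The case $d=1$.} Diagonalizing the form shows that $\delta\geq\varepsilon_i/2$. Equality holds only if $\varepsilon_i$ is even and the determinant of the primitive form has valuation at least $\varepsilon_i$. If $\lambda=\varepsilon_i\alpha_i^\vee$, then $P_i$ is a unit and $\delta=\varepsilon_i$. By induction, every component of $C_\lambda$ has codimension at least $(|\lambda|+1)/2$.

Suppose that equality holds and $|\lambda|>1$. Then $\varepsilon_i=2m$, and generically on $C$
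\[\bm_i(x)=z^{\lambda_i-2m}\begin{pmatrix}z^{2m}a&z^mb\\z^mb&c\end{pmatrix},\qquad a,c\in\fo^\times,\quad b\in\fo.\]
For generic $u\in\bar\kappa$ the element $y_i(z^mu)$ keeps $x$ in $C$. It replaces $b$ by $b+uc$. So the leading coefficient of $R_i^2/P_i$ is not constant on $C$. This function is $T(\fo)$-invariant and equals $a_i(n)^2\alpha_i(t)$ at $t\cdot n$. Hence $a_i$ has a pole with non-constant leading coefficient on $\cY$.

\emph{The case $d=2$.} Here $\delta=\varepsilon_i$, so $\codim C\geq|\lambda|$ by induction. The number $\varepsilon_i$ is the generic pole order of $a_i(n_2)$. Let $\varepsilon_i'$ be that of $a_i(n_1)$. By symmetry some $\varepsilon_i'$ is positive. Conjugation by $T(\fo)$ preserves $\cY$, and it scales $a_i(n_1)$ and $a_i(n_2)$ by mutually inverse values of $\alpha_i$. Since $p\nmid|Z|$, the generic orbit in $\ba(\cY)$ has dimension $\sum_i\max(\varepsilon_i,\varepsilon_i')$. This proves everything except in the case
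\[\codim C=|\lambda|>1,\qquad\varepsilon_i=\varepsilon_i'=1,\qquad\varepsilon_j=\varepsilon_j'=0\quad(j\ne i).\]

In this case, suppose first that $\val\Delta_i'=\lambda_i-1-m$ generically, with $m\geq1$. Right multiplication by $y_i(z^mu)$ fixes $R_i$ and $P_i$, and changes the leading coefficient of $L_i$. Now $L_iR_i/P_i$ is $\bT(\fo)$-invariant and equals $a_i(n_1)a_i(n_2)\alpha_i(t)$ at $t\cdot n$. So the product of the two residues is not constant on $\cY$. Together with conjugation by $T$, this gives $\dim\ba(\cY)=2$.

Otherwise all entries of $\bm_i$ have valuation at least $\lambda_i-1$ on $C$. The generic point of $K_iC$ lies in $C_{\lambda-\alpha_i^\vee}$, and $\codim K_iC\le|\lambda|-1$. So it is the generic point of a component. At this point $\val R_i\geq\lambda_i-1$. Also $\val R_j\geq\lambda_j$ for $j\ne i$, because $R_j$ is left $K_i$-invariant. By \eqref{top} we get $\lambda=\alpha_i^\vee$, a contradiction.
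\end{proof}

\subsection{Mean squares}

Let $m(\mu,\lambda)$ be the mean value of $|\Omega(t,\Phi_\mu)|^2$ over the $t$ with $\val t=2\mu^-+\lambda$.

\begin{proposition}\label{mean}
For both $d=1$ and $d=2$ we have:
\begin{enumerate}
\item $m(0,\lambda)=O(q^{-1})$ if $|\lambda|=1$, and $m(0,\lambda)=O(q^{-2})$ if $|\lambda|\geq2$;
\item $m(\mu,\lambda)=O(q^{-1/2})$ if $\lambda\neq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The group $\bT(\fo)$ has at most $2^r$ orbits on the $t$ of given valuation. Moving $t$ within an orbit amounts, up to a factor of modulus one, to conjugating $\bpsi$. The simple roots map $\bT(\fo)$ onto a subgroup of bounded index in $(\fo^\times)^{dr}$. Extending the average to $\fo^{dr}$ and using orthogonality of characters, we get
\[m(0,\lambda)\ll q^{-d|\lambda|}\max_t\#\{(y,y')\in\cY_t^2:\ba(y)=\ba(y')\}.\]
For $|\lambda|\geq2$, Proposition \ref{dim} shows that the variety on the right has dimension at most $d|\lambda|-2$. Over $\bar\kappa$ it does not depend on $t$. Together with Lemma \ref{exact}, this proves (1).

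For $d=1$, part (2) follows from \eqref{expX} and the bound for $\dim\cY_t$. Let $d=2$. We claim that
\begin{equation}\label{c0}
c_0(\tilde f_\mu)=O(q^{-1/2})\qquad(\mu\neq0).
\end{equation}
On $N(F)$ the function $\tilde f_\mu$ is invariant under conjugation by $T(\fo)$. Its absolute value is $f_{2\mu}$, whose integral over $N(F)$ is $O(1)$. The average of the $T(\fo)$-conjugates of $\psi_N$ equals $1$ on the set $N_0$ where all $a_i$ are integral. Elsewhere it is $O(q^{-1/2})$, by the bound for Gauss sums. Hence
\[|c_0(\tilde f_\mu)|\le\int_{N_0}f_{2\mu}+O(q^{-1/2})=\int_{N(F)}f_{2\mu}\psi_N+O(q^{-1/2}).\]
The last integral is $O(q^{-1})$ by \eqref{triang} and the Casselman--Shalika formula. This proves \eqref{c0}. By \eqref{triang} the same bound holds for $c_0(\tilde h_\mu)$.

Put $f^\dagger(g)=\overline{f(g^{-1})}$. The Iwasawa decomposition gives $\sum_\nu|c_\nu(f)|^2=c_0(f^\dagger*f)$. The product $\tilde h_\mu^\dagger*\tilde h_\mu$ is $\tilde h_0$ plus a combination of other $\tilde h_{\mu'}$ with coefficients independent of $q$. Therefore
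\[\sum_{\nu\ne2\mu^-}|c_\nu(\tilde h_\mu)|^2=O(q^{-1/2}).\]
By Proposition \ref{dim}, the term of index $\nu$ in \eqref{expG} is $O(|c_\nu(\tilde h_\mu)|)$. For the remaining term $\nu=2\mu^-$ we repeat the argument for (1), conjugating only the character of $n_1$. Since $(a_i(n_1))$ is not constant on any component, this term has mean square $O(q^{-1})$.
\end{proof}

\section{Self-duality theorem}

We keep the field $\kappa$ of Section 3. Fix a dominant $\mu\in\Lambda'$ and $\lambda\geq0$ in $\Lambda$, and put $m_i=-\langle\omega_i,2\mu^-\rangle$. Fix a non-trivial character $\psi_0$ of $\kappa$ and a polynomial $\upsilon\in\kappa[z]$ with $\upsilon(0)\neq0$.

Let $\cB$ be the variety of tuples of polynomials $b=(Q_i,u_i)_{i\in I}$ of the following kind. Each $Q_i$ is monic of degree $\lambda_i$ and prime to $\upsilon$. Each $u_i$ is prime to $Q=z\prod Q_j$ and has degree less than $\deg Q$. Define $t_b$ by $\Delta_i(t_b)=z^{-m_i}Q_iu_i$. For $b\in\cB(\mathbb F_{q^n})$ put
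\begin{equation}\label{family}
\omega_d(b)=q^{-nr\deg Q/2}\;\Omega_0(t_b,\Phi_\mu)\prod_{v\mid Q,\ v\neq0}\Omega_v(t_b,\Phi_0).
\end{equation}
Here $v$ runs over closed points of the affine line over $\mathbb F_{q^n}$. The integral $\Omega_v$ is taken over the completion at $v$, with the character $a\mapsto\psi_0(\mathrm{tr}\res_v a\upsilon\,dz)$. We identify $\overline{\mathbb Q}_\ell$ with $\C$.

\begin{theorem}\label{dual}
The function $\omega_d$ is the trace function of a class $\cK_d(\psi_0)$ in the Grothendieck group of mixed sheaves on $\cB$. The Verdier dual of this class is $\cK_d(\psi_0^{-1})$.
\end{theorem}

\subsection{The family and its compactification}

For a point of $\cB$ over a ring $R$, put $\cO=\varprojlim R[z]/Q^n$. We define a Schubert variety $\cS$ at $z=0$ and a space $\cW$ over it.
\begin{itemize}
\item If $d=1$, let $\cS=\overline{\mathrm{Gr}}{}_{G'}^{-\mu^-}$. A point of $\cW$ is a pair $(x,g)$ with $x\in X(\cO[1/z])$, $g\in\cS$ and $x\cdot g\in X(\cO)$.
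\item If $d=2$, let $\cS=\overline{\mathrm{Gr}}{}_G^{2\mu}$. A point of $\cW$ is an element $x\in G(\cO[1/z])$ whose class lies in $\cS$.
\end{itemize}
In both cases $\dim\cS=d\sum m_i$. The map $\cW\to\cS$ is formally smooth and $\bG(\cO)$-equivariant. We write $x(w)$ for the element $x$ attached to $w\in\cW$. Its matrix coefficients in $V_i$ lie in $z^{-m_i}\cO$.

Consider triples $(b,g,w)$, modulo $\bG(\cO)$, such that
\[g\in\bG(\cO[1/Q]),\qquad x(w)=t_b\cdot g,\qquad g^{-1}\bv\text{ has coordinates in }\cO.\]
The last condition is imposed for the highest weight vector $\bv$ of each fundamental representation of $\bG$. These are closed conditions in an ind-projective Beilinson--Drinfeld Grassmannian over $\cB$. Let $\overline\cZ$ be the reduced ind-scheme that they define.

At a geometric point of $\overline\cZ$ and a zero $v$ of $Q$, we can write
\begin{equation}\label{defect}
g=n\,(z-v)^{-\nu}k,\qquad n\in\bN(\cO_v[1/Q]),\quad k\in\bG(\cO_v),\quad \nu\geq0.
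\end{equation}
The bound on $\Delta_i(x(w))$ bounds $\nu$. The poles of $n$ are then bounded, since the coordinates of $n$ are regular functions on $\bX^\circ$. So $\overline\cZ$ is a projective scheme over $\cB$.

Let $j:\cZ\to\overline\cZ$ be the open subscheme where the vectors $g^{-1}\bv$ vanish nowhere. On $\cZ$ we can locally take $g=n\in\bN(\cO[1/Q])$. The $i$-th simple root coordinates of $n$ are $R_i/\Delta_i$ and $L_i/\Delta_i$, so they lie in $Q_i^{-1}\cO$. In particular, the integrals in \eqref{family} do not change if $t_b$ is multiplied by an element congruent to $1$ modulo $Q$.

Let $\cF$ be the tensor product of the following two complexes on $\cZ$. The first is the Artin--Schreier sheaf of $\frac2d\res(\sum\ba(n)\,\upsilon\,dz)$. The second is the pullback of the intersection complex of $\cS$, normalized to have degree and weight zero on the open orbit. For $d=2$ we use the monodromic complex of Lemma \ref{IC}, pulled back through the lift $s(t_b)\cdot n$ of $x(w)$.

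We shall use the following consequence of Weierstrass preparation and of $p\neq2$. Let $R$ be Noetherian and complete with respect to an ideal $\fm$. Suppose that $\delta_i\in z^{-m_i}\cO$ reduce to $\Delta_i(t_b)$ for some $b\in\cB(R/\fm)$. Then
\begin{equation}\label{weier}
\delta_i=\Delta_i(t_{b'}\epsilon^2)
\end{equation}
for a lift $b'\in\cB(R)$ of $b$ and an $\epsilon\in T(\cO)$ congruent to $1$ modulo $\fm$ and modulo $Q'$. The ring $\cO$ does not depend on the lift $Q'$ of $Q$. We embed $\epsilon$ diagonally in $\bT$.

\begin{lemma}\label{smooth}
The scheme $\cZ$ is smooth over the quotient of $\cS$ by a jet group of $\bG$. It has pure dimension $r\deg Q+d|\lambda|$.
\end{lemma}

\begin{proof}
Take a point $(b,n,w)$ over a quotient of a local Artin ring, and a lift of the image of $w$ in $\cS$. Lift $w$ accordingly, and apply \eqref{weier} to the $\Delta_i(x(w))$. We get $x(w)=t_{b'}\cdot\epsilon n'$ with $n'$ lifting $n$. This proves smoothness.

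Over the open orbit of $\cS$, the same argument identifies the tangent space of $\cZ$ with
\[T_w\cW\,/\,\big(Q\,\mathrm{Lie}\,T(\cO)\oplus\mathrm{Lie}\,\bN(\cO)\big).\]
By the formula for the volume form, the sublattice $\mathrm{Lie}\,T(\cO)\oplus\mathrm{Lie}\,\bN(\cO)$ has colength $d(|\lambda|-\sum m_i)+\dim\cS=d|\lambda|$ in $T_w\cW$.
\end{proof}

\subsection{Cleanness}

\begin{proposition}\label{clean}
The map $j_!\cF\to Rj_*\cF$ is an isomorphism.
\end{proposition}

\begin{proof}
Let $y_0=(b_0,g_0,w_0)$ be a geometric point outside $\cZ$. We construct a one-parameter deformation of a formal neighbourhood of $y_0$. It will fix $y_0$ and multiply $\cF$ by a non-constant local system.

At some $v$ we have $g_0=n_0(z-v)^{-\nu}k_0$ as in \eqref{defect}, with $\nu\neq0$. Choose a simple root $\alpha$ of $\bG$ with $\langle\alpha,\nu\rangle\geq1$. For a variable $u$ put
\[n_u=n_0\,x_\alpha\big(u/(z-v)\big)\,n_0^{-1},\qquad k_u=g_0^{-1}n_ug_0\]
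at $v$, and $n_u=k_u=1$ at the other zeros of $Q$. By the choice of $\alpha$, the element $k_u$ has no pole.

Let $(A,\fm)$ be the completed local ring of $\overline\cZ_{\bar\kappa}$ at $y_0$, and represent its tautological point by $(b,g,w)$. Let $R$ be the $\fm$-adic completion of $A[u]$, and let $\pr:\Spec R\to\overline\cZ$ be the projection. Over $R$ put $w'=wk_u$ and $x'=x(w')\cdot g^{-1}$. The $\Delta_i(x')$ are matrix coefficients of $x(w')$ on the vectors $g^{-1}\bv$, so they lie in $z^{-m_i}\cO$. Modulo $\fm$ we have $x'=t_{b_0}\cdot n_u$. By \eqref{weier},
\[x'=t_{b'}\cdot\epsilon n',\qquad n'\in\bN(\cO[1/QQ']),\qquad n'\equiv n_u\pmod\fm.\]

Put $g'=\epsilon n'g$, so that $x(w')=t_{b'}\cdot g'$. The vectors $g'^{-1}\bv$ are unit multiples of the $g^{-1}\bv$. They vanish nowhere on $\Spec\cO[1/Q']$, because the $\Delta_i(x')$ are units there. So they determine $g'$ over $\cO[1/Q']$ up to a left factor in $\bN$, and the equation $x(w')=t_{b'}\cdot g'$ determines that factor. Hence $g'\in\bG(\cO[1/Q'])$. Since $R$ is reduced, $(b',g',w')$ defines a morphism
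\[\varphi:\Spec R\to\overline\cZ.\]
It agrees with $\pr$ for $u=0$, and it is constant with value $y_0$ modulo $\fm$. Moreover $\varphi^{-1}\cZ=\pr^{-1}\cZ$.

We compare $\varphi^*\cF$ and $\pr^*\cF$ on this open set. The images of $w$ and $w'$ in $\cS$ differ by $k_u$, and the intersection complex is equivariant. If $g=nk$, then $g'=(\epsilon n'n\epsilon^{-1})(\epsilon k)$. Conjugation by $\epsilon$ does not affect the polar parts $\ba$. So the phase changes by
\[h=\tfrac2d\res\big(\textstyle\sum\ba(n')\,\upsilon\,dz\big)\in R.\]
For $d=2$ we must also compare the two lifts of $x(w')$ to the central extension. Their ratio $\tau$ equals the ratio of the two lifts $s(t_{b'})\cdot\epsilon n'$ and $s(t_b)\cdot gk_ug^{-1}$ of $x'$. Conjugation by $g$ is defined without choosing a lift of $g$, so both are defined over $R$, and $\tau\in R^\times$. Thus
\[\varphi^*\cF\simeq\pr^*\cF\otimes\mathcal E\]
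for a rank one local system $\mathcal E$ on all of $\Spec R$. Modulo $\fm$, the unit $\tau$ is constant and $h$ is a non-zero multiple of $u$. So $\mathcal E$ is not constant on the line $\Spec\bar\kappa[u]$.

The morphism $\pr$ is regular, so $Rj_*$ commutes with $\pr^*$. The base change morphism for $\varphi$ is therefore a map
\[\varphi^*Rj_*\cF\longrightarrow\pr^*Rj_*\cF\otimes\mathcal E,\]
and it is an isomorphism along $u=0$. Let $H$ be a cohomology group of the stalk of $Rj_*\cF$ at $y_0$. On the line we obtain a map from the constant sheaf $H$ to $H\otimes\mathcal E$ which is bijective at the origin. Every such map is zero. Hence $H=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dual}]
Let $\pi:\cZ\to\cB$ be the projection. By Lemma \ref{smooth} and Proposition \ref{clean}, the Verdier dual of the class of $R\pi_!\cF(\frac12\dim\cZ)$ is the same class formed with $\psi_0^{-1}$. By the Lefschetz trace formula, its trace function is $\omega_1$ if $d=1$.

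If $d=2$, then by Lemma \ref{IC} the trace function differs from $\omega_2$ only by Weil indices. These occur as products $\prod_{v\mid Q}\gamma_v(a)^{\pm1}$, where $a$ is a unit of $\cO[1/Q]$. After multiplication by an even power of $z$, we may assume that $a\in\cO$. The product is then the normalized Gauss sum of the non-degenerate quadratic form $\res(a^{-1}y^2\upsilon\,dz)$ on the vector bundle $\cO/a$ over $\cB$. Up to a fixed sign, it is the trace function of a lisse sheaf of rank one. The dual of that sheaf is obtained by inverting $\psi_0$. We tensor with these sheaves.
\end{proof}

\section{Equivariant distributions and the open orbit}

In this section local fields have characteristic zero. The group acts on test functions by $(g\Phi)(x)=\Phi(x\cdot g)$. A distribution $D$ on $\bX(F)$ is \emph{equivariant} if $D(n\Phi)=\bpsi(n)^{-1}D(\Phi)$ for $n\in\bN(F)$. A point $x$ is \emph{relevant} if $\bpsi$ is trivial on its stabilizer $\bN_x(F)$.

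Let $\fg=\mathrm{Lie}\,\bG$, with root vectors $e_\alpha,f_\alpha$ given by the pinning, and write $\bpsi(\exp Y)=\psi(\ell(Y))$. Let $\theta_x$ be the involution of $\bG$ whose fixed group is the stabilizer of $x$. An invariant form identifies $T_x^*\bX$ with the $(-1)$-eigenspace of $\theta_x$ in $\fg$.

\begin{lemma}\label{boundary}
Let $x\notin\bX^\circ$ be relevant. After translation by $\bN(F)$, the involution $\theta_x$ preserves $\bT$ and a set $J$ of one or two simple roots, and it acts by $-1$ on
\[e=\sum_{\alpha\in J}e_\alpha\qquad\text{and}\qquad f=\sum_{\alpha\in J}f_\alpha.\]
In particular $e$ is conormal to the orbit $x\cdot\bB$, and the cocharacter $\nu=\sum_{\alpha\in J}\alpha^\vee$ fixes $x$.
\end{lemma}

\begin{proof}
By the Bruhat decomposition, and by \cite{Spr} if $d=1$, we may assume that $x$ normalizes $T$. Since $x\notin T$, there is a simple root $\alpha$ with $\theta_x\alpha>0$. Then $e_\alpha+\theta_xe_\alpha$ lies in the Lie algebra of $\bN_x$, so it is killed by $\ell$. Hence $\theta_x\alpha$ is simple and $\theta_xe_\alpha=-e_{\theta_x\alpha}$. Take $J=\{\alpha,\theta_x\alpha\}$.
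\end{proof}

\subsection{The non-archimedean case}

Let $F$ be $p$-adic. For the purpose of induction we allow $G$ and $\bX$ to be replaced by a standard Levi subgroup $M$ and by $\bX\cap M$. Lemma \ref{boundary} and the proofs below apply in that generality. For a smooth representation $V$ and a unipotent radical $U$, let $V(U)$ be the kernel of $V\to V_U$.

The next lemma is a version of the standard fact that a split stratum survives in a Jacquet module; compare \cite{BK}. Let $\beta\in\fg$ be the derivative of a cocharacter over $F$, and let $\fg=\fu^-\oplus\mathfrak l\oplus\fu$ be the corresponding decomposition, with $U=\exp\fu$. Fix a lattice $\cL$ compatible with the eigenspaces of $\beta$, and put $K_n=\exp\varpi^n\cL$ for large $n$. The cover splits canonically over these groups. Write $\psi_\xi(\exp Y)=\psi(\langle\xi,Y\rangle)$.

\begin{lemma}\label{stratum}
Let $K$ be an open subgroup. Let $n_0$ be large, and let $n$ be large in terms of $n_0$. Suppose that $0\ne v\in V$ transforms under $K_n$ by $\psi_\xi$, where $\xi=\pm\varpi^{-n-n_0}\beta$. Then $\C[K]v\not\subset V(U)$.
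\end{lemma}

\begin{proof}
We may assume that $K$ normalizes $\cL$. Put $m=\lceil3n/5\rceil$. The group $K_m$ acts on $\C[K_m]v$ through an abelian quotient. So we may replace $v$ by a $K_m$-eigenvector with character $\psi_{\xi'}$, where $\varpi^{n+n_0}\xi'$ is within $O(q^{-n_0})$ of $\pm\beta$. The map $K\times\mathfrak l\to\fg$ is submersive at $(1,\pm\beta)$. After translating $v$ by $K$, we may therefore assume that $\xi'\in\mathfrak l$.

The pairing $\psi(\langle\xi',[Y,Y']\rangle)$ puts $\fu$ and $\fu^-$ in duality. Let $\cL^\sharp\subset\fu\oplus\fu^-$ be the dual of $\varpi^m\cL\cap(\fu\oplus\fu^-)$; its size is about $q^{-2n/5}$. The group $K_m\exp\cL^\sharp$ acts on the $\psi_{\xi'}$-eigenspace of $K_m$ through a finite Heisenberg group. Hence this eigenspace is a sum of Schr\"odinger representations. Each is realized on functions on a finite subquotient of $\fu$, with $\fu$ acting by translations and $\fu^-$ by characters.

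Let $\cL^+=\varpi^{\lfloor n/2\rfloor}\cL\cap\fu$, let $\cL^-\subset\fu^-$ be its dual, and put $U^\pm=\exp\cL^\pm$. Let $E$ be the subspace of the eigenspace fixed by $U^+$ and $U^-$. In each Schr\"odinger representation it is the line spanned by the characteristic function of $\cL^+$. So $E\cap\C[K]v\neq0$.

Fix an element $a$ which is central in the Levi subgroup with Lie algebra $\mathfrak l$ (in its cover, if $d=2$) and strictly contracts $U$. For large $n$, the space $aE$ lies in the same eigenspace, and it is given by the characteristic function of $\Ad(a)\cL^+$. Let $e_{U^+}$ denote averaging over $U^+$. It follows that $e_{U^+}a$ maps $E$ injectively to itself. Its $k$-th power is $a^ke_{a^{-k}U^+a^k}$, and the groups $a^{-k}U^+a^k$ exhaust $U$. Hence $E\cap V(U)=0$.
\end{proof}

\begin{proposition}\label{padic}
Let $D$ be an equivariant distribution. Suppose that the space $V$ of Whittaker functions $W_\Phi(g)=D(g\Phi)$ is admissible. If $D$ vanishes on $\bX^\circ(F)$, then $D=0$.
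\end{proposition}

\begin{proof}
We use induction on the semisimple rank. For a torus $\bX=\bX^\circ$, and there is nothing to prove.

\emph{Step 1. Let $P=MU$ be a proper standard parabolic subgroup. If $\Phi$ is supported in $\bX_P^\circ$, then $W_\Phi\in V(\bU)$.}

Let $a$ run over central elements of $\mathbf M(F)$, or of its cover, that contract $\bU$. By \cite[\S6]{CS} there is a Whittaker functional $\ell_M$ on the admissible module $V_\bU$ such that $W(a)=\ell_M(aW)$ for all sufficiently contracting $a$. The $\bU$-coinvariants of $C_c^\infty(\bX_P^\circ)$ form the space of test functions on $\bX\cap M$, up to a twist. So $\Phi\mapsto\ell_M(W_\Phi)$ defines an equivariant distribution $D_M$ on $\bX\cap M$, whose space of Whittaker functions is admissible.

If $\Phi$ is supported in $\bX^\circ$, then $W_\Phi(a)=0$ for all $a$. The function $a\mapsto\ell_M(aW_\Phi)$ is finite under translations and vanishes on a cone, so it is zero. By induction $D_M=0$. Hence, for $\Phi$ supported in $\bX_P^\circ$ and $m$ in a compact subset of $\mathbf M(F)$,
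\begin{equation}\label{deep}
W_\Phi(ma)=0\quad\text{for all sufficiently contracting }a.
\end{equation}

The contragredient $V^\vee$ is a quotient of the space of Whittaker functions that are compactly supported modulo $\bN$. The $\bU^-$-coinvariants of that space are spanned by functions $W'$ supported on the open set $\bN\mathbf M\bU^-$. Indeed, on the other double cosets the character is non-trivial on the stabilizers \cite{BH}. For such $W'$, \eqref{deep} gives $\langle aW_\Phi,W'\rangle=0$ for sufficiently contracting $a$. Casselman's pairing between $V_\bU$ and $(V^\vee)_{\bU^-}$ is perfect, so $W_\Phi\in V(\bU)$.

\emph{Step 2.} Suppose that $D\ne0$. Choose a $\bB$-orbit of maximal dimension that meets the support of $D$, and a point $x$ of the intersection. All points of the support are relevant, so we may take $x$ as in Lemma \ref{boundary}. Scale the invariant form so that $\langle f,e_\alpha\rangle=\ell(e_\alpha)$ for $\alpha\in J$. Put
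\[c=\langle\alpha,\nu\rangle\in\{1,2\}\quad(\alpha\in J),\qquad\beta=f+2e/c.\]
The triple $(2e/c,2\nu/c,f)$ is an $\mathfrak{sl}_2$-triple, so $\beta$ is the derivative of a non-central cocharacter. Since $\theta_x\beta=-\beta$, the parabolic subgroup attached to $\beta$ has an open orbit through $x$. It is conjugate to some $P^d$. Let $U$ be its unipotent radical. By Step 1 there is an open subgroup $K$ such that
\begin{equation}\label{inU}
\C[K]W_\Phi\subset V(U)\quad\text{for all $\Phi$ supported near }x.
\end{equation}

Choose coordinates $x\cdot\exp Y_1\exp Y_2\exp Y_3$ near $x$. Here $Y_1$ and $Y_3$ run over subspaces of $\mathrm{Lie}\,\bT$ and $\mathrm{Lie}\,\bN$, and $Y_2$ is transversal to the orbit. Near $x$ we have
\[D=\zeta(Y_1)\otimes\delta(Y_2)\otimes\psi(\ell(Y_3))\,dY_3\]
for a distribution $\zeta$ whose support contains $0$. The cocharacter $\nu$ fixes $x$ and commutes with $\bT$. So for even $l>0$, a translate $D_l$ of $D$ has the same form up to a constant, with $\ell$ replaced by $\ell\circ\Ad\nu(\varpi^{-l})$. This multiplies $\ell(e_\alpha)$ by $\varpi^{-cl}$ for $\alpha\in J$. For the other simple roots it multiplies $\ell(e_\alpha)$ by an element of $\fo$.

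Take $cl=n+n_0$, with $n_0$ and $n$ as in Lemma \ref{stratum}, and put $\xi=\varpi^{-cl}\beta$. By subdivision, for all large $n$ there is a ball near $0$ on which $\zeta$ has non-zero mass, and whose radius is a given constant times $q^{-n}$. Centre it at a point $Y_1^0$ of the support of $\zeta$. The point $x_1=x\cdot\exp Y_1^0$ is relevant, so $\theta_{x_1}\beta=-\beta$ by the proof of Lemma \ref{boundary}.

Let $\Phi$ be $\psi(-\langle\xi,Y_2+Y_3\rangle)$ times the characteristic function of the coordinate box of that radius around $x_1$. The phase has differential $-\xi$ at $x_1$, and its quadratic terms are negligible for large $n$. So, for a suitable choice of the constant, $\Phi$ transforms under $K_n$ by $\psi_{-\xi}$. On the box, the phases of $\Phi$ and $D_l$ cancel along $Y_2=0$. Thus $D_l(\Phi)\neq0$, and $W_\Phi\ne0$. Now \eqref{inU} contradicts Lemma \ref{stratum}.
\end{proof}

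\subsection{The archimedean case}

Let $F$ be a finite product of archimedean local fields, and let $\mathfrak z$ be the centre of the complexified enveloping algebra of $G(F)$.

\begin{proposition}\label{arch}
Let $\Sigma$ be a closed discrete set of characters of $\mathfrak z$. For $\sigma\in\Sigma$, let $D_\sigma$ be an equivariant distribution with $D_\sigma(z\Phi)=\sigma(z)D_\sigma(\Phi)$. Suppose that $\sum_\sigma|D_\sigma(\Phi)|$ is bounded by a Schwartz seminorm of $\Phi$. If $\sum_\sigma D_\sigma$ vanishes on $\bX^\circ(F)$, then every $D_\sigma$ is zero.
\end{proposition}

\begin{proof}
\emph{Step 1. Each $D_\sigma$ vanishes on $\bX^\circ(F)$.}

On the open orbit we have $D_\sigma(\Phi)=j_\sigma(\Omega(\cdot,\Phi))$ for a distribution $j_\sigma$ on $T(F)$. An element $z\in\mathfrak z$ acts on $\Omega(\cdot,\Phi)$ by its radial part $H_z$, a Toda operator. It is a polynomial in invariant vector fields and in the functions $\alpha_i(t)^{-1}$ at the various complex embeddings. Its constant term is given by the Harish-Chandra homomorphism. This follows from the Poincar\'e--Birkhoff--Witt theorem, since $\theta_t$ maps each negative root vector to $\pm\alpha(t)^{-1}$ times a positive one, with $\alpha$ the corresponding positive root of $G$.

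Let $T^+$ be the set where $|\alpha_i(t)|>1$ for all $i$ and at all places. The equations for $j_\sigma$ have regular singularities at infinity in $T^+$. By \cite[Appendix]{CM}, $j_\sigma$ is analytic, and far out in $T^+$ it has a convergent expansion
\begin{equation}\label{expansion}
j_\sigma(t)=\sum_\chi\chi(t)\,p_\chi(\log|t|).
\end{equation}
The $p_\chi$ are polynomials of bounded degree. The $\chi$ are obtained from finitely many characters by multiplying with monomials in the $\alpha_i^{-1}$.

Take $\varphi_0\in C_c^\infty(T(F))$ and $\vartheta\in C_c^\infty(T^+)$, and put $\varphi_n=\varphi_0*\vartheta^{*n}$. Let $z_1,\dots,z_s$ generate $\mathfrak z$. We claim that there is a constant $C$ with the following property: for any $z\in\mathfrak z$ and any $k$,
\begin{equation}\label{growth}
\|H_{z_j}^nH_z\varphi_n\|_{C^k}\le C^n\qquad\text{for all large }n.
\end{equation}
Expand the operator into at most $C_1^n$ words, and in each word move the monomials to the left. A word whose monomials have total degree $m$ becomes a monomial of degree $m$ times at most $C_1n$ factors of the form $\partial+O(m)$. On the support of $\varphi_n$ the monomial is at most $e^{-\epsilon mn}$, for some $\epsilon>0$. The derivatives can be distributed over the $n$ factors $\vartheta$. So the word contributes at most $(C_2(1+m)^{C_1}e^{-\epsilon m})^n$. The base is bounded in $m$, which proves \eqref{growth}.

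Fix $\sigma_0\in\Sigma$ and a large $R$. Only finitely many $\sigma$ satisfy $|\sigma(z_j)|<R$ for all $j$. Choose $z$ with $\sigma_0(z)=1$ that is killed by all the others among them. From $\sum_\sigma j_\sigma(H_z\varphi_n)=0$ we get
\[|j_{\sigma_0}(\varphi_n)|\le R^{-n}\sum_j\sum_\sigma|j_\sigma(H_{z_j}^nH_z\varphi_n)|\le(C_3/R)^n\]
for large $n$, with $C_3$ independent of $R$. Here we used \eqref{growth}, the Schwartz bound, and the fact that the support of $\varphi_n$ has at most exponential size. Thus $j_{\sigma_0}(\varphi_n)$ decays faster than any exponential.

Suppose that $p_\chi\neq0$ for some $\chi$ in the expansion of $j_{\sigma_0}$. Choose $\vartheta$ with $\int\vartheta\chi\neq0$. Outside a finite set of terms, \eqref{expansion} contributes $o(|\int\vartheta\chi|^n)$ to $j_{\sigma_0}(\varphi_n)$. Choose $\varphi_0$ so that it turns $\chi p_\chi$ into $\chi$ and kills the other terms of this finite set. Then $j_{\sigma_0}(\varphi_n)\sim(\int\vartheta\chi)^n$, a contradiction. Hence $j_{\sigma_0}=0$.

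\emph{Step 2.} We follow the argument of \cite{Sha,AG}, at one place at a time. Suppose that $D_\sigma\neq0$. Restrict it to a neighbourhood of an orbit of maximal dimension that meets its support, and consider its top transversal symbol along the orbit. The group $\bN_x$ acts unipotently on the normal space at $x$, so the symbol is supported at relevant points. Take such a point $x$ as in Lemma \ref{boundary}.

On equivariant distributions, the Casimir element acts as an operator from $\mathrm{Lie}\,\bT$ plus a non-zero multiple of the vector field dual to $\ell$. At a complex place we use the holomorphic Casimir element. The first operator is tangent to the orbit. The vector field is transversal at $x$, since it pairs with the conormal vector $e$ to give $\ell(e)\neq0$. So the Casimir element raises the transversal order. This is impossible for an eigendistribution.
\end{proof}

\section{Proofs of the main theorems}

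\subsection{The fundamental lemma}

We use the orthogonality relations for perverse sheaves \cite[Chapter 1]{Kat}. If two geometrically simple perverse sheaves are pure of weight zero, the inner product of their trace functions over $\mathbb F_{q^n}$ tends to $1$ when they are equal, and to $0$ when they are geometrically non-isomorphic.

\begin{lemma}\label{katz}
Let $\cK$ be a class in the Grothendieck group of mixed sheaves on $\cB$. If $\sum_{b\in\cB(\mathbb F_{q^n})}|\cK(b)|^2\to0$ as $n\to\infty$, then every simple perverse sheaf occurring in $\cK$ has negative weight.
\end{lemma}

\begin{proof}
Let $w$ be the largest weight that occurs. By orthogonality, the sum equals $q^{nw}(\sum_{\mathcal P}|a_{\mathcal P}(n)|^2+o(1))$. Here $\mathcal P$ runs over the geometric constituents of weight $w$, and $a_{\mathcal P}(n)$ is the normalized trace of Frobenius on the virtual multiplicity space. We put $a_{\mathcal P}(n)=0$ when $\mathcal P$ is not defined over $\mathbb F_{q^n}$. Each $a_{\mathcal P}$ is a linear combination of sequences $\zeta^n$ with $|\zeta|=1$, and they are not all zero. So they do not all tend to zero. Hence $w<0$.
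\end{proof}

\begin{proof}[Proof of Theorem \ref{FL}]
First let $F=\kappa((z))$. We estimate $\sum_b|\omega_1(b)-\omega_2(b)|^2$ over $\mathbb F_{q^n}$. The polynomials $Q_i$ define a divisor $\sum_v\lambda_v\,v$ with coefficients $\lambda_v\geq0$ in $\Lambda$. If the coefficient at $v=0$ is zero and $|\lambda_v|\le1$ for all other $v$, then $\omega_1(b)=\omega_2(b)$ by Lemma \ref{exact}.

Consider any other divisor. As the $u_i$ vary, the local components of $t_b$ are independent and equidistributed modulo $Q$, among the elements of the given valuations. Hence
\[\sum_{(u_i)}|\omega_d(b)|^2\le m_0(\mu,\lambda_0)\prod_{v\neq0}m_v(0,\lambda_v),\]
where $m_v$ denotes the mean square at $v$. Fix the degrees of the points $v$ and their coefficients; there are finitely many choices. The number of such divisors is at most $\prod_{v\ne0}q_v$. By Proposition \ref{mean}, the numbers $m_0(\mu,\lambda_0)$ and $q_vm_v(0,\lambda_v)$ are bounded, and at least one of them tends to zero. So the whole sum tends to zero.

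By Lemma \ref{katz}, the class $\cK_1(\psi_0)-\cK_2(\psi_0)$ has only negative weights. The same holds for $\psi_0^{-1}$. By Theorem \ref{dual} the two classes are dual to each other, so both vanish. Thus $\omega_1=\omega_2$.

Now take $Q_i=z^{\lambda_i}$. We obtain $\Omega(t,\Phi_0*h_\mu)=\Omega(t,\tilde h_\mu)$ for all $t$ with $\val t=2\mu^-+\lambda$. These integrals involve $\psi$ only on a bounded set, and on such a set every $\psi$ of conductor $\fo$ is given by some $\upsilon$. Together with Lemma \ref{exact}(1), this proves the theorem in positive characteristic.

For characteristic zero we use the transfer principle \cite{CL,CGH}. It states that, for large $p$, the validity of an identity between integrals of motivic exponential functions, for all values of the parameters and all additive characters of the given conductor, depends only on the residue field. We apply it to
\[\Omega(t,\Phi_0*f_\mu)=\Omega(t,\tilde f_\mu),\]
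with $t$ and $\mu$ as parameters, after clearing half-integral powers of $q$. The Weil indices are Gauss sums over the residue field. By \eqref{basis}, it remains to see that the sign in an equation $n_1^*s(t)n_2=\pm k_1s(t')k_2$, with $k_1,k_2\in K$, is definable. Both sides are words of bounded length in root elements. The Steinberg relations put such a word in Bruhat normal form in a bounded number of steps. The resulting sign is piecewise a product of tame Hilbert symbols of rational functions, so it is definable.
\end{proof}

\subsection{Regularization of theta series}

For a $B$-orbit $O\subset X$ in characteristic zero and $x\in O$, let $T_O$ be the identity component of the image of $B_x$ in $T$. Let $\chi_O$ be the character $\det(\fn/\fn_x)-\rho$ of $T_O$, written additively, where $\fn=\mathrm{Lie}\,N$.

\begin{lemma}\label{coroot}
If $O$ is not open, then $T_O$ contains a coroot $\beta^\vee$ with $\langle\chi_O,\beta^\vee\rangle=1$.
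\end{lemma}

\begin{proof}
We use descending induction on $\dim O$. There is a simple root $\alpha=\alpha_i$, with minimal parabolic subgroup $P=MU$, such that the dense $B$-orbit $O'$ in $O\cdot P$ is larger than $O$. If $O'$ is open in $X$, then $O$ contains a point $x\in M$ with $\bm_i(x)$ antidiagonal. This point is fixed by $\alpha^\vee$, and $N_x=1$. So we can take $\beta=\alpha$.

Otherwise choose $x'\in O'$ fixed by $T_{O'}$, and $g\in P$ with $x=x'\cdot g\in O$. The identity component of $P_{x'}$ fixes the point $gB$ of $P/B\simeq\mathbb P^1$ and moves the point $B$. So conjugation by $g^{-1}$ maps $T_{O'}$ to $T_O$. It suffices to show that $\chi_O$ pulls back to $\chi_{O'}$.

The contributions of $\mathrm{Lie}\,U$ to the two characters agree. The root $\alpha$ contributes $\alpha/2$ if the stabilizer in $N$ lies in $U$, and $-\alpha/2$ otherwise. If $\alpha$ is trivial on $T_{O'}$, we are done. If not, we may take $g$ to be the simple reflection, and the image of $P_{x'}$ in $\mathrm{PGL}_2$ is the opposite Borel subgroup. The contributions are then $\alpha/2$ for $x'$ and $-\alpha/2$ for $x$, and the reflection exchanges them.
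\end{proof}

For a finite place $v$ of $k$ of odd residue characteristic, let $h_v^\circ$ be the spherical function on $G'(k_v)$ with Satake transform $\prod_\beta(1-q_v^{-1}e^{\beta^\vee})^m$. Here $\beta$ runs over all roots, and $m$ is the number of $B$-orbits on $X$.

\begin{proposition}\label{rapid}
If $\Phi\in C_c^\infty(X(\A))$ is $G'(\fo_v)$-invariant, then $\Theta_{\Phi*h_v^\circ}$ and its derivatives are rapidly decreasing, continuously in $\Phi$.
\end{proposition}

\begin{proof}
Put $\Psi=\Phi*h_v^\circ$. The constant term of $\Theta_\Psi$ along a proper standard parabolic subgroup $P=MU$ is
\[\Theta_{\Psi,P}(g)=\sum_{x\in X(k)/U(k)}\int_{U_x(\A)\backslash U(\A)}\Psi(x\cdot ug)\,du.\]
We claim that the terms with $x\notin X_P^\circ$ vanish. At $v$ they factor through the equivariant map to the representation induced from
\[E=C_c^\infty\big((X\setminus X_P^\circ)(k_v)\big)_U.\]
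The spherical vectors of $E$ embed in its Jacquet module for $T$, on which Hecke operators act through their Satake transforms. This Jacquet module is filtered by the spaces $C_c^\infty(O(k_v))_N$ with $O$ not open. The group $T_O(k_v)$ preserves each $N(k_v)$-orbit in $O(k_v)$ and scales its measure. So it acts on the normalized Jacquet module by $|\chi_O|$. By Lemma \ref{coroot}, each step of the filtration is killed by one of the operators $1-q_v^{-1}e^{\beta^\vee}$. This proves the claim.

Let $x\in X_P^\circ(k)$, and let $\alpha_i$ be a simple root outside $M$. For $b\in B(\A)$, the product formula gives $|\Delta_i(x\cdot ub)|_\A=|(2\omega_i)(b)|_\A$. The left side is bounded on compact subsets of $X(\A)$. Hence $\Theta_{\Psi,P}(g)=0$ as soon as $\omega_i$ is large on the Iwasawa component of $g$. It follows that $\Theta_\Psi$ equals its Arthur truncation for a large truncation parameter. Since $\Theta_\Psi$ has uniform moderate growth, the proposition follows from \cite[Lemma 1.4]{Art}.
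\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{global}

The Satake parameter of an irreducible spherical generic representation of $G'(k_v)$ does not have $q_v$ as an adjoint eigenvalue \cite{LiJ}. So $c$ is non-degenerate under either condition of the theorem, and $\hat h_v^\circ(c_v)\neq0$ for infinitely many $v$. We have
\begin{equation}\label{regul}
\int\Theta_{\Phi*h_v^\circ}\,\phi=\hat h_v^\circ(c_v)\int\Theta_\Phi\,\phi
\end{equation}
if $\phi$ has parameter $c_v$ at $v$, and either $\phi$ is a cusp form or both $\phi$ and $\Theta_\Phi$ are square-integrable. With Proposition \ref{rapid}, this justifies the remark on square-integrability in the introduction.

Let $S$ be a large finite set of places. We require that Theorem \ref{FL} holds outside $S$, and that the vectors and test functions witnessing the assumed condition are unramified outside $S$. Fix $v\notin S$ with $\hat h_v^\circ(c_v)\neq0$. Let $\cH^S$ be the spherical Hecke algebra away from $S$, and put $[N]=N(k)\backslash N(\A)$.

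\emph{The geometric sides.} For a test function $\Phi_S$ on $X(k_S)$, put
\[\Theta^1(\Phi_S)=\Theta_{(\Phi_S\otimes\Phi_0^S)*h_v^\circ}.\]
For a genuine test function $f_S$ on $\Gt(k_S)$, let $f$ be its product with $\tilde h_v^\circ$ and with the units at the other places, and put
\[\Theta^2(f_S)(g)=\int_{[N]}\sum_{\delta\in G(k)}f(n^*\delta g)\,\psi_N(n)\,dn.\]
This is a compactly supported function on $G(k)\backslash\Gt(\A)$. By Proposition \ref{rapid}, both $\Theta^d$ are continuous equivariant maps to the smooth vectors of the respective $L^2$-spaces. For $h\in\cH^S$, write $\Theta*h$ for the right convolution of $\Theta$ with $h$ or $\tilde h$. Let $W^1$ and $W^2$ denote integration over $[N]$ against $\psi_N^2$ and $\psi_N$.

Say that $\Phi_S$ and $f_S$ \emph{match} if they are supported in $\bX^\circ(k_S)$ and $\Omega(\cdot,\Phi_S)=\Omega(\cdot,f_S)$. On either side, every test function supported in $\bX^\circ(k_S)$ has a match, because $\bX^\circ\simeq T\times\bN$. For matching functions only rational points of $\bX^\circ$ contribute. Unfolding and using the product formula, we can write each side of the next identity as $\sum_{t\in T(k)}\prod_w\Omega_w(t,\cdot)$. So Theorem \ref{FL} gives
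\begin{equation}\label{RTF}
W^1(\Theta^1(\Phi_S)*h)=W^2(\Theta^2(f_S)*h)\qquad(h\in\cH^S).
\end{equation}

\emph{The spectral sides.} In each of the two $L^2$-spaces, let $\Pi^d$ be the subspace of vectors that are spherical outside $S$ with Hecke eigenvalues $c$. It lies in the discrete spectrum. Indeed, in the spectral decomposition \cite{MW}, which includes covering groups, the Satake parameter at $v$ takes a given value only on a null set of each continuous family. Let $\pr$ be the orthogonal projection onto the complex conjugate of $\Pi^d$.

The union of the two joint spectra of $\cH^S$ is compact and metrizable. On it, the functions $\hat h$ form a self-adjoint algebra that separates points. By the Stone--Weierstrass theorem, there are $h_n$ such that $\hat h_n$ converges boundedly and pointwise to the characteristic function of $\{c\}$. Convolution with $h_n$ then converges strongly to $\pr$, also on smooth vectors. Put $D^d=W^d\circ\pr\circ\,\Theta^d$. Passing to the limit in \eqref{RTF}, we get
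\begin{equation}\label{spectral}
D^1(\Phi_S)=D^2(f_S)\qquad\text{for matching functions.}
\end{equation}

\emph{Extension from the open orbit.} The $D^d$ are equivariant distributions on $\bX(k_S)$. We claim that $D^d=0$ if $D^d$ vanishes on $\bX^\circ(k_S)$. Decompose $D^d=\sum_\sigma D_\sigma$ according to infinitesimal characters. At a fixed finite level, the discrete spectrum contains only finitely many irreducible summands whose infinitesimal character lies in a given bounded set. This follows from \cite{MW}, since such summands contain one of finitely many $K_\infty$-types.

Fix the test functions at the finite places of $S$, with support in $\bX^\circ$. By the Sobolev inequality, $\sum_\sigma|D_\sigma(\Phi)|$ is bounded by the $L^2$-norms of finitely many derivatives of $\Theta^d(\Phi)$. These are bounded by a Schwartz seminorm of the archimedean component, because $\Theta^d$ is equivariant and $\bX(k_\infty)$ is a finite union of orbits. By Proposition \ref{arch}, each $D_\sigma$ vanishes whenever the finite components are supported in $\bX^\circ$.

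Now fix $\sigma$, a finite place $w\in S$, and the test functions away from $w$. The associated space of Whittaker functions at $w$ is admissible. Indeed it is semisimple, only finitely many irreducible representations occur at each level, and each has a finite-dimensional space of Whittaker functionals. Applying Proposition \ref{padic} at the finite places of $S$ in turn, we get $D_\sigma=0$. This proves the claim. By \eqref{spectral}, we conclude that
\[D^1\neq0\iff D^2\neq0.\]

\emph{Conclusion.} Let $\Pi_0^d\subset\Pi^d$ be the closed invariant subspace of vectors whose Fourier coefficient, for $\psi_N^2$ or $\psi_N$ respectively, vanishes on the $k_S$-points of the group. Let $\Pi_1^d$ be its orthogonal complement. By equivariance, $D^d=0$ if and only if the complex conjugate of each $\pr\Theta^d(\Phi)$ lies in $\Pi_0^d$. Equivalently, $D^d=0$ if and only if
\[\int\Theta^d(\Phi)\,\phi=0\qquad\text{for all }\phi\in\Pi_1^d\text{ and all }\Phi.\]

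Let $d=1$. By the Casselman--Shalika formula, the Fourier coefficient of a vector of $\Pi_0^1$ vanishes on all of $G'(\A)$. Hence $\Pi_1^1$ is the sum of the spherical subspaces of the $\psi^2$-generic discrete representations with parameters $c$ outside $S$. By \eqref{regul} and the choice of $S$, we see that $D^1\neq0$ if and only if (1) holds.

Let $d=2$. Conjugation by the Tits lift of the longest Weyl element sends each $(x_i(a)^*)^{-1}=y_i(a)$ to an element $x_{i'}(-a)$. So the integrals $\int\Theta^2(f_S)\phi$ are, up to the factor $\hat h_v^\circ(c_v)$, the integrals of the $\psi_N$-Fourier coefficient of $\phi$ against all genuine test functions on $\Gt(k_S)$. Therefore $D^2\neq0$ if and only if $\Pi_1^2\neq0$. By the choice of $S$, this is equivalent to (2). The theorem follows.\qed

\end{document}
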